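# The Growth Rates of Vector Addition Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all asymptotic growth rates of vector addition systems with states (VASS). Up to a constant factor in the input size $n$, a finite unbounded worst-case running time is a composition of fast-growing functions applied to $n^k$ or to $2^{n^k\log n}$. Every such rate occurs, and the rate of a given system is computable. The same list governs counter values, VASS games, and the functions weakly computable by Petri nets. For strongly connected VASS we compute the rate in quasi-polynomial time, and we show that doing so is at least as hard as solving parity games.

## 1. Introduction

A $d$-dimensional VASS is a finite directed graph $(Q,T)$ whose transitions $t$ have a source $\mathrm{src}\,t$, a target $\mathrm{tgt}\,t$ and an update $\Delta(t)\in\mathbb Z^d$. A run follows transitions and adds their updates to a vector of counters, which must stay in $\mathbb N^d$. The *termination complexity* $L(n)$ is the supremum of the lengths of runs whose initial counters are at most $n$.

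### Previous results

Finiteness of $L$ is decidable in polynomial time by the method of Kosaraju and Sullivan [8]. Zuleger [14] dualized this method into a complete construction of ranking functions and obtained tight bounds $\Theta(n^k)$ for conservative VASS (see also [4]). He asked for precise bounds for non-conservative VASS. The best answers so far are the following.

- Leroux [10] proved that $L$ is polynomially bounded or at least $2^{\Omega(n)}$.
- Zuleger [15] showed that in the polynomial case $L=\Theta(n^k)$ for strongly connected VASS, with $k$ computable in polynomial time. Ajdarów and Kučera [2] determined the degree for arbitrary VASS and VASS games.
- Kučera, Leroux and Velan [9] determined the level of $L$ in the Grzegorczyk hierarchy, in polynomial time for each fixed level.
- Unbounded weakly computable functions are $\Omega(n)$ [12, 11]. The authors of [11] note that little is known about which functions are weakly computable.

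Recent work on probabilistic VASS [1] also concerns the boundary between polynomial and exponential growth. To my knowledge, no general tight bounds were known beyond polynomials. The results above do not distinguish $2^n$ from $n!$ or from $2^{2^n}$.

### New results

Let $F_1(x)=2x$ and $F_{a+1}(x)=F_a^{\,x}(1)$, where a superscript on $F_a$ denotes iteration. Thus $F_2(x)=2^x$ and $F_3$ is the tower function. Logarithms are binary. A **rate** is a function

$$F_{a_1}\circ\dots\circ F_{a_m}\circ b,\qquad m\ge0,\quad a_1\ge\dots\ge a_m\ge2,$$

whose *base* $b(n)$ is $n^k$ or $n^k\lceil\log n\rceil$ for an integer $k\geq 1$. The second base is allowed only if $m\ge1$ and $a_m=2$.

For nondecreasing functions, write $f\preceq g$ if there is $c$ with $f(n)\le g(cn)$ for all large $n$. Write $f\approx g$ if $f\preceq g\preceq f$. The list of rates begins

$$n\prec n^2\prec\dots\prec2^n\prec2^{n\log n}\prec2^{n^2}\prec\dots\prec2^{2^n}\prec2^{2^{n\log n}}\prec\dots\prec F_3(n)\prec F_3(n^2)\prec\cdots$$

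**Theorem A.** Each of the following functions of $n$ is bounded, or infinite for all large $n$, or equivalent under $\approx$ to a unique rate. The case and the rate are computable.

1. Given a VASS, states $q_0,q_1$ and $x_0,x_1\in\mathbb N^d$: the supremum, over runs from $(q_0,x_0+nx_1)$ to state $q_1$, of the length, of the number of uses of a given transition, or of the final value of a given counter.
2. The termination complexity of a VASS or of a VASS game (defined in Section 6).

**Theorem B.** Every rate is equivalent to the termination complexity of a strongly connected VASS.

A function $f:\mathbb N\to\mathbb N$ is *weakly computable* if, in some VASS started with $n$ in an input counter and $0$ elsewhere, $f(n)$ is the largest value of an output counter reachable at a given final state.

**Corollary C.** Up to $\approx$, the unbounded weakly computable functions are exactly the rates.

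For example, no weakly computable function grows like $n\log n$, $n^{3/2}$, $2^{\sqrt n}$, $2^{n\log^2n}$ or $F_3(n\lceil\log n\rceil)$.

**Theorem D.**

1. For strongly connected VASS, the rate of $L$ is computable in quasi-polynomial time.
2. Solving parity games reduces in polynomial time to deciding whether $L=2^{O(n^k)}$, given $k$ and a strongly connected VASS with $L=2^{n^{O(1)}}$.
3. For arbitrary VASS and VASS games, the rate of $L$ is computable in polynomial space.

Part 3 is optimal for games, where deciding $L=O(n^2)$ is already PSPACE-hard [2].

### Method

For each counter $i$ and transition $t$, we record the sum of the values of $i$ at the moments when $t$ is taken. These sums obey the rules of a simple monotone device, a *budget machine*. Conversely, a strongly connected VASS can simulate this machine with only a constant-factor loss in its input (Section 5). We remove minima from budget machines in Section 3 and determine their growth in Section 4.

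Throughout, $c$ denotes a positive integer that depends on the system but not on $n$, and may change between occurrences.

## 2. Arithmetic of rates

Put $B(u,v)=\binom{u+v}{u}$. The standard binomial estimates give, for $u,v\ge1$,

$$(1+v/u)^u\le B(u,v),\qquad\text{and}\qquad B(u,v)\le(1+v/u)^{3u}\ \text{ if }u\le v.\tag{1}$$

Monotone operations on functions respect $\preceq$.

**Lemma 1.** Let $g,h$ be rates and $a\ge2$.

- (a) Distinct rates are strictly ordered by $\prec$, and $g\prec h$ implies $g(n)<h(n)$ for large $n$.
- (b) $cg\approx g$. If $g$ is not polynomial, then $g^c\approx g$. Hence $gh$ is equivalent to a rate.
- (c) $F_a\circ g$ is a rate or is equivalent to $g$.
- (d) $F_a^{\,cg}(h)\preceq\max(h,F_{a+1}\circ g)$.
- (e) If $g\succeq2^{2^n}$, then $g^{(\log g)^c}\approx g$.
- (f) $h^g$ and $B(g,h)$ are equivalent to rates.

*Proof.* (a) Cancel common outer functions, which are strictly increasing. If only bases remain, the claim is clear. Otherwise, for some $j$, one side is at least $F_j(n)$ and the other is a base or is at most $F_{j-1}^{\,c}(n)$. Since $F_j(n)\geq 2^n$ and $F_j(n)=F_{j-1}^{\,c}(F_j(n-c))$, the first side eventually exceeds the second, even after the argument of the second is multiplied by a constant.

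(b) Use $b(2n)\ge2b(n)$ for bases, and $F_j(2x)\ge F_j(x)^2$ for $j,x\ge2$.

(c) If $F_a\circ g$ is not a rate, then $g$ begins with $F_j$ for some $j>a$. Use $F_a(F_j(x))\le F_j(x+1)$.

(d) The maximum is equivalent to a rate $M=F_j\circ M'$ with $j\ge a+1$. If $j=a+1$, then $g\preceq M'$ and $F_a^{\,cM'}(M)=F_j((c+1)M')\preceq M$. If $j>a+1$, then $F_a^{\,cM}(M)\le F_{a+1}((c+1)M)\preceq M$ by (c).

(e) If $g=2^{g'}$, apply (b) to the non-polynomial rate $g'$. Otherwise $g^{(\log g)^c}\preceq2^g\preceq g$ by (c).

(f) Let $M=\max(h,2^g)$. If $M\succeq2^{2^n}$, then $M\preceq h^g\preceq M^{\log M}\preceq M$. Otherwise $g$ is polynomial, and $h$ is polynomial or $2^b$ for a base $b$. Then $g\log h$ has the order of a base.

For $B$, assume $g\preceq h$. If $g=h$, then $B(g,h)\approx2^g$. If $g\prec h$, then $B(g,h)\approx h^g$. The upper bound is $(h+1)^g$. The lower bound is $(h/g)^g$ when $g$ is polynomial, and $\max(h,2^g)\approx h^g$ otherwise. ∎

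All these operations are effective.

## 3. Budget machines

A **budget machine** has finitely many *inputs*, with fixed values in $\{2,3,\dots,\infty\}$, one of which is $n$. It also has a finite set $E$ of *registers*, initially $0$. An *expression* has the form $\max(n,\psi)$, where $\psi$ is built from inputs and registers by $\max$ and $\min$. We usually leave the outer maximum with $n$ implicit.

Each register $e$ has two expressions, its *amount* $\alpha_e$ and its *budget* $\beta_e$. A *$c$-run* is a finite sequence of firings. At valuation $f\in\mathbb N^E$, the $k$-th firing of $e$ is allowed if $k\le c\beta_e(f)$. It adds to $f_e$ a natural number at most $c\alpha_e(f)$.

A *run* is a $1$-run, and $\mathrm{val}_e$ is the supremum of $f_e$ over runs. Registers never decrease, so along every run

$$f_e\le\alpha_e(f)\,\beta_e(f).\tag{2}$$

In asymptotic statements, each input is a rate or $\infty$.

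**Lemma 2.** The supremum of $f_e$ over $c$-runs is equivalent to $\mathrm{val}_e$.

*Proof.* Multiply the inputs by $c^2$. Replace each firing of amount $a$ by $c$ firings of amount $ca$. Expressions are monotone and homogeneous, so the result is a run, and its final valuation is multiplied by $c^2$. Apply Lemma 1(b). ∎

We may therefore exceed budgets by constant factors in lower bounds. In particular, a fixed number of runs can be performed one after another, adding their valuations. Thus all registers can attain their values simultaneously, up to $\approx$.

A *cover* of an expression $\varphi$ is a set $Y$ of inputs and registers, containing $n$, such that $\varphi\le\max Y$ identically. By distributivity, $\varphi$ is the minimum of $\max Y$ over its covers. A *selection* $\sigma$ replaces every amount and budget by the maximum over one of its covers. Write $\mathrm{val}^\sigma_e$ for the resulting values.

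**Lemma 3.** $\mathrm{val}_e\approx\min_\sigma\mathrm{val}^\sigma_e$.

The proof adapts the interleaving argument for positional strategies [5].

*Proof.* Clearly $\mathrm{val}_e\le\mathrm{val}^\sigma_e$. Conversely, let $y\le\min_\sigma\mathrm{val}_e^\sigma$ be finite. For every $\sigma$, choose a run of its machine that raises $e$ to at least $y$.

We interleave these runs, letting $f$ be the sum of their current valuations. At each step choose a selection $\sigma$ that attains all the minima at $f$. If its run is finished, then $f_e\ge y$ and we stop. Otherwise perform its next firing.

By monotonicity, this firing is allowed by the amounts and budgets of $\sigma$ at $f$, which equal the original ones. So each of the interleaved runs separately respects the original budgets. The result is a $c$-run, where $c$ is the number of selections. ∎

## 4. Machines without minima

Fix a selection. Draw an *$\alpha$-edge* from $e$ to each member of the cover of $\alpha_e$, and a *$\beta$-edge* to each member of the cover of $\beta_e$. We treat the strongly connected components of the registers from the bottom up.

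Let $C$ be a component with $m$ registers. Suppose its outside successors have values equivalent to rates or to $\infty$. We may replace them by inputs with those values: for upper bounds by monotonicity, and for lower bounds by raising them first.

Let $a_e$ and $b_e$ be the largest outside $\alpha$-successor and $\beta$-successor of $e\in C$. Let $Z$ be the maximum of all $a_e$ and $b_e$.

For a set $D$ of registers, let $D^-$ consist of those members of $D$ that have a $\beta$-edge into $D$. Call $e\in C\setminus C^-$ *clocked* and put $\theta_e=b_e$. Such a register fires at most $\theta_e$ times. For $e\in C^-$ put $\theta_e=\infty$.

The *bottleneck* of a cycle is the least $\theta_e$ on it. Let $u_e$ be the largest bottleneck of a simple cycle leaving $e$ by an $\alpha$-edge. Define $v_e$ likewise for $\beta$-edges. If there is no such cycle, use the value $1$.

When there is no cycle of $\beta$-edges, define the *rank* of a set $W$ recursively. It is $0$ if $W$ is acyclic. Otherwise it is the maximum of $1+\mathrm{rank}(D^-)$ over the components $D$ of $W$ that contain a cycle. This is well founded because $D^-\ne D$.

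**Proposition 4.** If $Z=\infty$ or $C$ has a cycle of $\beta$-edges, all values in $C$ are infinite for large $n$. Otherwise they are all equivalent to the following function.

- **Case 0.** If $C=\{e\}$ is acyclic: $a_eb_e$.
- **Case 1.** If $C$ has rank $1$ and no register has edges of both kinds into $C$:
$$P_1=\max\Big(Z,\ \max_{e\in C\setminus C^-}B(u_e,b_e),\ \max_{e\in C^-}a_e^{\,v_e}\Big).$$
- **Case 2.** If $C$ has rank $1$ and some register has edges of both kinds into $C$: $\max(Z,2^{P_2})$, where $P_2=\max_{e\in C}B(u_e,v_e)$.
- **Case 3.** If $C$ has rank $r\ge2$: $\max(Z,F_{r+1}(\theta^*))$. Here $\theta^*$ is the largest of the finite values $\theta_e$ for which $\{e'\in C:\theta_{e'}\ge\theta_e\}$ has rank at least $r$.

For large $n$ the order of the inputs is fixed, by Lemma 1(a). So each of $Z,a_e,b_e,u_e,v_e,\theta^*$ appearing here is a fixed rate or $1$. By Lemma 1, each of the four functions is equivalent to a computable rate.

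### 4.1 Lower bounds

Suppose $e\to e'$ is an edge and $e'$ has value at least $y$. To *push level $y$* along the edge, fire $e$ twice with amount $y$ if it is an $\alpha$-edge, and $y$ times with amount $2$ if it is a $\beta$-edge. Afterwards $f_e\ge2y$.

If the levels pushed along a fixed $\beta$-edge at least double each time, their total cost is at every moment at most $2\beta_e$. Hence a cycle of $\beta$-edges gives unbounded values.

Pushing along shortest paths spreads any level from one register or outside successor to all of $C$, with one push per register. This settles $Z=\infty$ and shows that all values in $C$ are equivalent. Case 0 is immediate. In the other cases we first raise all of $C$ to $Z$.

**Rank 1.** Fix a simple cycle through $e$ with bottleneck $\theta$. We have $\theta\le Z$, so every register on it now has budget at least $\theta$. A *lap* pushes a level reached by $e$ backwards around the cycle, up to the successor of $e$. We can afford $O(\theta)$ laps whose levels at least double.

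(i) Suppose a cycle with bottleneck $u_e$ leaves $e$ by an $\alpha$-edge, and $\beta_e\ge b\ge u_e$. Put $k=\lceil1+b/u_e\rceil$. Firing $e$ $k$ times and making a lap multiplies the level by $k$. After $3u_e$ rounds, $e$ has fired $O(b)$ times, and the level is at least $B(u_e,b)$ by (1). We can always take $b=u_e$, which gives at least $2^{u_e}$. If $e$ is clocked, we can take $b=b_e$.

(ii) Suppose a cycle with bottleneck $v_e$ leaves $e$ by a $\beta$-edge. At level $y$, fire $e$ $y$ times and make a lap. This multiplies the level by $a_e$. After $v_e$ rounds the level is at least $a_e^{v_e}\ge2^{v_e}$.

This proves the lower bound in Case 1. It also covers the terms of $P_2$ with $u_e=1$ or $v_e=1$.

(iii) Suppose both cycles exist. Call the one with the larger bottleneck *fast*, breaking ties arbitrarily. Put $w=\min(u_e,v_e)$ and $k=\lceil1+\max(u_e,v_e)/w\rceil$. Then $2\le k\le Z$ for large $n$.

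A *stage* starts with the successors of $e$ on both cycles at least $y^2$, where $y\ge Z$. Starting from $\ell=y^2$, we do the following $2k-2$ times: raise $e$ to $y\ell$, make a lap on the fast cycle, and replace $\ell$ by $y\ell$. To raise $e$:

- If the fast cycle leaves by the $\alpha$-edge, fire $e$ $y$ times with amount $\ell$. The whole stage costs at most $2y^2\le2\beta_e$ firings of $e$.
- If it leaves by the $\beta$-edge, fire $e$ $\ell\le\beta_e$ times with amount $y$.

One lap on the other cycle ends the stage, with $y$ replaced by $y^k$. In both alternatives the costs at $e$ sum geometrically to $O(\beta_e)$.

We can start with $y=Z$, by firing $e$ $Z$ times and making a lap on each cycle. Then $3w$ stages use $O(\max(u_e,v_e))$ fast laps and $O(w)$ other laps. They reach $Z^{k^{3w}}\ge2^{B(u_e,v_e)}$. This proves the lower bound in Case 2.

**Higher rank.** Let $D\subseteq C$ be strongly connected of rank at least $j\ge1$. We prove two claims by induction on $j$. Only registers of $D$ fire, and the cost bounds hold at every moment.

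- $(\mathrm I_j)$ If all of $D$ is at least $y\ge1$, we can raise all of $D$ to $F_j(y)$. Each $e\in D\setminus D^-$ fires $O(1)$ times, and each $e\in D^-$ fires $O(\min(\beta_e,F_j(y)))$ times.
- $(\mathrm{II}_j)$ If all registers of $D$ are positive and have budget at least $\theta$, we can raise all of $D$ to $F_{j+1}(\theta)$. Each $e\in D$ fires $O(\min(\beta_e,F_{j+1}(\theta)))$ times.

For $(\mathrm I_1)$, push $y$ along one edge inside $D$ from each register.

For $(\mathrm{II}_j)$, apply $(\mathrm I_j)$ $\theta$ times, at levels $1,F_j(1),F_j^2(1),\dots$. Registers outside $D^-$ fire $O(\theta)$ times. For $e\in D^-$, the costs of completed applications sum geometrically to $O(y)$, where $y\le\beta_e$ is the current level. The application in progress obeys its own bound.

For $(\mathrm I_{j+1})$, choose a component of $D^-$ of rank at least $j$. Its budgets are at least $y$. Apply $(\mathrm{II}_j)$ to it with $\theta=y$, and spread the level $F_{j+1}(y)$ through $D$.

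In Case 3, apply $(\mathrm{II}_r)$ with $\theta=\theta^*$ to a component of $\{e:\theta_e\ge\theta^*\}$ of rank at least $r$.

### 4.2 Upper bounds

Case 0 follows from (2). For Cases 1 and 2 we give the edges inside $C$ positive weights whose product on every simple cycle is at least $1$. Let $s_e$ be the least product along a path ending at $e$, including the empty path. If all weights are at least $\varepsilon\le1$, then

$$\varepsilon^m\le s_e\le1,\qquad s_{e'}\le w\,s_e\quad\text{for every edge }e\to e'\text{ of weight }w.\tag{3}$$

**Case 1.** Write $P=P_1$. Edges from $e\in C^-$ get weight $1/a_e$. Edges from a clocked $e$ get weight

$$w_e=P^{(m+1)/\theta_e}-1\ \ge\ (\log P)/\theta_e.$$

Consider a simple cycle with bottleneck $\theta$, and put $\rho=P^{1/\theta}$. For $e\in C^-$ on it, $\theta\le v_e$ gives $a_e\le\rho$. For clocked $e$ on it, $\theta\le u_e$ and (1) give $\rho\ge1+\theta_e/\theta\ge2$. Thus $\log P\geq\theta$ and $w_e\ge\theta/\theta_e\ge1/\rho$.

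So all weights on the cycle are at least $1/\rho$, and the weight at the bottleneck is $\rho^{m+1}-1\ge\rho^m$. Hence (3) holds with $\varepsilon=1/Z$.

We maintain $f_e\le s_e\Phi$ for clocked $e$, starting with $\Phi=Z^{m+2}$. By (2), (3) and induction along the acyclic set $C^-$, the same inequality then holds on $C^-$. A firing of a clocked $e$ therefore adds at most $w_es_e\Phi$. In both steps the initial size of $\Phi$ takes care of outside successors.

Multiplying $\Phi$ by $1+w_e$ restores the invariant. Since $e$ fires at most $\theta_e$ times, all values are at most $Z^{m+2}P^{m(m+1)}\approx P$.

**Case 2.** We show that for *every* component of rank $1$,

$$\mathrm{val}_e\le Z^{P_2^{\,c}}.\tag{4}$$

In Case 2 we have $P_2\succeq2^n$, so (4) and Lemma 1(e) give the required bound.

Write $P=P_2$, and call $e$ *active* if $\theta_e\le P$. Edges from an active $e$ get weight $w_e=P^{m/\theta_e}$. For the other registers, $\alpha$-edges get weight $p_e=u_e/(u_e+v_e)$ and $\beta$-edges get weight $1-p_e$. By (1),

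$$p_e^{-u_e}\le P,\qquad(1-p_e)^{-v_e}\le P.$$

On a simple cycle with bottleneck $\theta$, all weights are therefore at least $P^{-1/\theta}$. The bottleneck register $e$ is active, since $\theta\le u_e\le P$, and it contributes $P^{m/\theta}$. So (3) holds with $\varepsilon=1/P$, and the inactive registers form an acyclic set.

We maintain $f_e\le2^{s_e\Phi}$ for active $e$, starting with $\Phi=P^{m+1}\log Z$. By induction along the inactive registers, these satisfy $\alpha_e\le2^{p_es_e\Phi}$ and $\beta_e\le2^{(1-p_e)s_e\Phi}$, and hence the same invariant by (2).

After a firing of an active $e$ we have $f_e\le2^{w_es_e\Phi+1}$. Replacing $\Phi$ by $w_e\Phi+P^m$ restores the invariant. There are at most $mP$ active firings, and the product of their factors $w_e$ is at most $P^{m^2}$. This proves (4).

**Case 3.** Let $W\subseteq C$ have rank at most $j$. Consider a segment of a run in which $W$ starts at most $y\ge2$ and its outside successors stay at most $y$. We claim that $W$ stays at most $y^c$ if $j=0$, and at most $F_{j+1}^{\,c}(y)$ if $j\ge1$.

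These families of bounds are closed under composition, so it suffices to treat one component $D$ of $W$. If $D$ is acyclic, it stays at most $y+y^2$. Otherwise the registers of $D\setminus D^-$ fire at most $my$ times in total, and each firing at most doubles the current bound. Between these firings, the induction hypothesis applies to $D^-$. The result is at most $y^{c^y}$ if $j=1$, and at most $F_j^{\,cy}(y)\le F_{j+1}((c+1)y)$ if $j\ge2$. This proves the claim.

Consequently, if $W\subseteq C$ has rank at most $r-1\ge1$ and each register of $C\setminus W$ fires at most $\theta$ times, then Lemma 1(d) gives

$$\mathrm{val}_e\le F_r^{\,c\theta}(Z)\preceq\max(Z,F_{r+1}(\theta)).\tag{5}$$

Apply this to $W=\{e:\theta_e>\theta^*\}$. Its rank is less than $r$, either by maximality of $\theta^*$ or because $W=C^-$. This completes the proof of Proposition 4. ∎

Together with Lemma 3, we conclude that **every register of every budget machine has a value equivalent to a computable rate or to $\infty$.**

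## 5. Strongly connected VASS are budget machines

Fix a strongly connected VASS with $d\geq1$ and at least one transition. Let $\|\Delta\|$ be the largest absolute value of an update entry.

### 5.1 Removing the control state

A *banked run* keeps a vector in $\mathbb N^d$, called a bank, at every state. A move chooses a simple cycle anywhere in the graph and changes the banks at the states of that cycle. The change is arbitrary, provided the banks stay nonnegative and their sum changes by the total update of the cycle.

**Lemma 5.** There is a constant $\kappa$ with the following property. Suppose a banked run changes the sum of the banks from $x$ to $x'$, and let $q_0,q_1$ be states. Then the VASS has a run from $(q_0,x+\kappa\mathbf1)$ to $q_1$ that ends with counters at least $x'$ and uses every transition at least as often.

The proof uses the classical idea of splicing cycles into a walk, in the order-preserving form associated with heaps of cycles [13].

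*Proof.* Let the moves use cycles $\gamma_1,\dots,\gamma_N$. Define a recursive procedure $\mathrm{Visit}(q,k)$, which starts and ends at $q$:

> While some uncompleted $\gamma_j$ with $j\le k$ contains $q$, take the least such $j$. Walk once around $\gamma_j$ from $q$, calling $\mathrm{Visit}(q',j-1)$ at each other state $q'$. Then declare $\gamma_j$ completed.

Cycles in progress have strictly decreasing indices, so no cycle is started twice. When $\gamma_j$ is started at $q$, all earlier cycles through $q$ are completed, so cycles nested inside it avoid $q$. Hence at most $|Q|$ cycles are in progress at any time.

When a cycle is completed, so are all earlier cycles that meet it. Thus at each state the completed moves form an initial segment of the moves involving that state. It follows that $x$ plus the updates of the completed cycles is a sum of bank contents that occur in the banked run, one for each state. In particular it is nonnegative.

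Follow a path of length at most $|Q|^2$ from $q_0$ to $q_1$ through all states, calling $\mathrm{Visit}(q,N)$ at each. This completes every cycle. The path and the cycles in progress change each counter by at most $\kappa=2|Q|^2\|\Delta\|$. ∎

### 5.2 The machine of a VASS

Let $\mathcal K$ be the cone of nonnegative vectors $(\mu_t,s_{i,q},w_{i,t},y_{i,q})$ such that $\mu$ is a circulation and, for all counters $i$ and states $q$,

$$s_{i,q}+\sum_{\mathrm{tgt}\,t=q}\big(w_{i,t}+\mu_t\Delta_i(t)\big)=y_{i,q}+\sum_{\mathrm{src}\,t=q}w_{i,t}.\tag{6}$$

Here $s$ is a supply, $y$ is a yield, and $w_{i,t}$ is the quantity of counter $i$ carried along $t$. This refines the constraint system of [8].

Fix a finite set $R$ of nonzero integer generators of $\mathcal K$. Write $r=(\mu^r,s^r,w^r,y^r)$ for $r\in R$.

The machine has an input $z_i\ge n$ for each counter $i$ and a register for each pair $(i,t)$. Put

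$$\Lambda_r(f)=\min\big(\{z_i:s^r_{i,q}>0\text{ for some }q\}\cup\{f_{i,t}:w^r_{i,t}>0\}\big),$$

where an empty minimum is an input of value $\infty$. Define

$$\varphi_{i,q}=\max_{r:\,y^r_{i,q}>0}\Lambda_r,\qquad\varphi_t=\max_{r:\,\mu^r_t>0}\Lambda_r,\qquad\alpha_{(i,t)}=\varphi_{i,\mathrm{src}\,t},\qquad\beta_{(i,t)}=\varphi_t.$$

Both maxima are automatically at least $n$, since $\mathcal K$ contains a vector with $w=0$ and all of $\mu,y$ positive.

**Theorem 6.** There is a constant $c$, independent of $n$ and $z$, such that:

- (a) If a VASS run starts with counters at most $z$, ends at $(q,x)$ and uses each $t$ exactly $N_t$ times, then some $c$-run of the machine ends at $f$ with $x_i\le c\varphi_{i,q}(f)$ and $N_t\le c\varphi_t(f)$.
- (b) Let a run of the machine end at $f$, and let $x_i\le\max_q\varphi_{i,q}(f)$ and $N_t\le\varphi_t(f)$ be finite. Between any two states there is a VASS run that starts with counters at most $cz$, ends with counters at least $x$, and uses each $t$ at least $N_t$ times.

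*Proof of (a).* Let $f_{i,t}$ be the sum of the values of counter $i$ just before the uses of $t$. Sum counter $i$ over all visits to a state, once by arrivals and once by departures. This gives (6) with $w=f$ and $\mu=N$. The supply is the initial vector at the initial state, and the yield is $x$ at $q$.

Add a simple path back to the initial state to make $\mu$ a circulation. Absorb its negative updates into $s$ and its positive updates into $y$. We obtain a vector of $\mathcal K$ with $w=f$, $\mu\ge N$, $y_{i,q}\ge x_i$, and $s_{i,q'}\le z_i+\|\Delta\|$ for all $q'$.

Write this vector as $\sum_r\lambda_rr$ with $\lambda_r\ge0$. The generators are nonnegative and integral, so $\lambda_r\le(1+\|\Delta\|)\Lambda_r(f)$. This gives both inequalities.

They hold for every prefix of the run. Hence firing each $(i,t)$ with the current value of counter $i$, whenever $t$ is used, is a $c$-run. ∎

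*Proof of (b).* Replace infinite inputs by a sufficiently large integer, and discard firings of amount $0$. Let $f^0=0,f^1,\dots,f^J=f$ be the valuations of the run. By Lemma 5 it suffices to construct a banked run. Every bank starts at $c_0z$, for a large constant $c_0$.

A *channel* is a pair $(r,e)$, where $e=(i,t)$ and $w^r_e>0$. Let $H\ge1$ bound the number of channels, let $A\ge1$ bound the entries of the generators, and put $M=2AH$.

To *execute* $r$, decompose $\mu^r$ into simple cycles and make one move for each, adding every update $\Delta(t)$ to the bank at $\mathrm{tgt}\,t$. Let $\lambda_r$ count the executions of $r$ so far.

Channels will receive *coupons*. Redeeming a coupon of value $a$ on $(r,(i,t))$ transfers $a\,w^r_{i,t}$ units of counter $i$ from the bank at $\mathrm{src}\,t$ to the bank at $\mathrm{tgt}\,t$. This can be done during an execution of any $r'$ with $\mu^{r'}_t>0$: schedule a cycle through $t$ last, and make the transfer in that move.

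Let $\delta_{r,e}$ be the total value redeemed on the channel $(r,e)$. Call the channel *short* if $\delta_{r,e}<\lambda_r$.

**Schedule.** There are phases $j=0,\dots,J$. If the $j$-th firing adds $a$ to $e$, then at the start of phase $j$ every channel $(r,e)$ receives $M$ coupons, each of value $2Ma$. The total value it has received is then $2M^2f^j_e$.

In phase $j$, as long as some $r$ has had fewer than $M^2\Lambda_r(f^j)$ *productive* executions, perform the following round.

1. Execute $r$. This execution is productive.
2. While some channel $(r',(i,t))$ is short, choose $r''$ with $\mu^{r''}_t>0$ and $\Lambda_{r''}(f^j)=\varphi_t(f^j)$. Execute $r''$, redeeming one coupon of that channel.

**Invariants.** Between executions in phase $j$,

$$\lambda_r\le2M^2\Lambda_r(f^j).\tag{7}$$

Productive executions contribute at most $M^2\Lambda_r(f^j)$. For the others, fix a channel with transition $t$, and let $j'\le j$ be the last phase in which $r$ served it. By the budget of its register, the channel had then received at most $M\varphi_t(f^{j'})=M\Lambda_r(f^{j'})$ coupons. Summing over channels gives at most $HM\Lambda_r(f^j)\le M^2\Lambda_r(f^j)$.

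By (7), a short channel satisfies $\delta_{r,e}<2M^2f^j_e$. So it has an unredeemed coupon, and step 2 is always possible.

No channel is short at the start of a round. A coupon has value at least $2M\ge H+1$. Hence a channel served in a round cannot become short again within the first $H+1$ executions of that round. It follows that each channel is served at most once, and the round has at most $H+1$ executions. Coupons are redeemed only on short channels, so for $j\ge1$

$$-(H+1)\ \le\ \delta_{r,(i,t)}-\lambda_r\ \le\ 2M\varphi_{i,\mathrm{src}\,t}(f^{j-1}).\tag{8}$$

In phase $0$, every channel has $\delta_{r,e}=\lambda_r=0$ by (7).

**The banks stay nonnegative.** By (6), between executions the bank at $q$ holds the following amount of counter $i$:

$$c_0z_i-\sum_r\lambda_rs^r_{i,q}+\sum_r\lambda_ry^r_{i,q}+\sum_{r,\ \mathrm{tgt}\,t=q}w^r_{i,t}(\delta_{r,(i,t)}-\lambda_r)-\sum_{r,\ \mathrm{src}\,t=q}w^r_{i,t}(\delta_{r,(i,t)}-\lambda_r).$$

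The first sum is $O(z_i)$ by (7). The third is at least $-AH(H+1)$.

For $j\ge1$, the productive executions of earlier phases make the second sum at least $M^2\varphi_{i,q}(f^{j-1})$. By (8), the fourth is at most $2AHM\varphi_{i,q}(f^{j-1})$, which is the same number. In phase $0$ the fourth sum vanishes.

Before the last move of an execution, the banks differ by only a constant from their values at its start. So a large $c_0$ keeps all banks nonnegative.

At the end $\lambda_r\ge\Lambda_r(f)$ for all $r$, so each $t$ has been used at least $\varphi_t(f)$ times. When we add up the banks, the third and fourth sums cancel. For large $c_0$, the total of counter $i$ is at least $\sum_{r,q}\lambda_ry^r_{i,q}\ge x_i$. ∎

Combining Theorem 6 with Sections 3 and 4 gives the following.

**Corollary 7.** Let $g_1,\dots,g_d$ be rates or $\infty$. One can compute $g'_i$ and $\ell_t$, each a rate or $\infty$, such that for some $c$ and all large $n$:

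- Every run starting with counters at most $g(n)$ ends with counters at most $g'(cn)$ and uses each $t$ at most $\ell_t(cn)$ times.
- Any finite counter values at most $g'(n)$ and transition counts at most $\ell_t(n)$ can be reached or exceeded simultaneously, between any two states, starting with counters at most $g(cn)$.

For a single state without transitions, take $g'=g$.

## 6. Proof of Theorem A

### Part 1

Lengths and transition counts can be recorded in a fresh counter. So consider the final value of a counter $i$.

Suppose first that the initial vector is $n\mathbf1$. A run follows one of finitely many paths through the strongly connected components. Apply Corollary 7 successively along each path and take the maximum. Transitions between components change the counters by constants, which Lemma 1(b) absorbs.

We reduce the general case to this one by a Karp–Miller construction [7]. Consider configurations with counters in $\mathbb N\cup\{\omega\}$. A *pump* at such a configuration is an executable cycle that decreases no finite coordinate and increases at least one. Its existence is a coverability question, hence decidable [7]. To *close* a configuration, repeatedly choose a pump and replace the coordinates it increases by $\omega$, until no pump exists.

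Build a VASS $V'$ whose states are closed configurations. Its initial state is the closure of $(q_0,x_0+\omega x_1)$, where $\omega\cdot0=0$. For each transition $t$ enabled at a state, add a transition with update $\Delta(t)$ to the closure of the successor.

Only finitely many states arise. Otherwise König's lemma gives an infinite path of distinct states. On it the set of $\omega$-coordinates is eventually constant, and Dickson's lemma then gives a pump at a closed configuration.

Every original run lifts to $V'$, and the finite coordinates of the state equal the corresponding counters. Its initial vector is at most $cn\mathbf1$.

Conversely, take a run of $V'$ from its initial state with counters $n\mathbf1$. At most $d$ pumps are used in the closures along it. Follow the run in the original VASS from $x_0+cnx_1$, inserting the $j$-th pump $c_jn$ times. Choose the constants so that $c\gg c_1\gg\dots\gg c_d\gg1$.

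The finite coordinates remain exact. The $j$-th insertion raises each new $\omega$-coordinate by at least $c_jn$ and lowers the older ones by $O(c_jn)$. After it, every $\omega$-coordinate therefore exceeds its value in the run of $V'$ by at least $c_jn/2$. So the run is valid.

Now consider the states of $V'$ above $q_1$ that have $\omega$ in coordinate $i$. If there are none, our function is bounded. Otherwise it is equivalent to the supremum of counter $i$ at those states from $n\mathbf1$, which we have already classified. ∎

### Part 2

In a *VASS game* [9, 2], each state belongs to Angel or Demon, and its owner chooses the next transition. A play ends if there is no transition or if the chosen one would make a counter negative. Let $\mathrm{Len}(q,x)$ be the supremum of the lengths Demon can force, and let $L(n)=\max_q\mathrm{Len}(q,n\mathbf1)$. An ordinary VASS is a game without Angel states.

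Identify all bounded functions and place them below the rates. We classify $\mathrm{Len}(q,g)$ for every vector $g$ of rates, by induction on the number of Angel states. The recursion follows the locking idea of [2]. States without transitions may be given to Demon.

Let $q$ be an Angel state with transitions $t_1,\dots,t_k$. Let $\mathrm{Len}_j$ refer to the game in which $q$ keeps only $t_j$ and belongs to Demon. Then

$$\mathrm{Len}(q,x)\le\min_j\mathrm{Len}_j(q,x)\le\mathrm{Len}(q,kx).$$

For the second inequality, Demon maintains one virtual play from $(q,x)$ in each of the $k$ games. Whenever Angel chooses $t_j$ at $q$, he resumes play $j$ until it returns to $q$. The real counters are the sum of the virtual ones, so the real play cannot end before a virtual play does. Hence $\mathrm{Len}(q,g)\approx\min_j\mathrm{Len}_j(q,g)$.

Let $q$ be a Demon state, and let $S$ be its component in the graph of Demon states. Apply Corollary 7 to $S$. If some $\ell_t$ is infinite, so is $\mathrm{Len}(q,g)$. Otherwise $g'$ is finite too, and both halves of the corollary give

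$$\mathrm{Len}(q,g)\approx\max\Big(\max_{t\text{ inside }S}\ell_t,\ \max_{t\text{ leaving }S}\mathrm{Len}(\mathrm{tgt}\,t,g')\Big).$$

Each exit leads to an Angel state or to a lower component, so the recursion terminates. ∎

## 7. Realizing the rates, and hardness

**Lemma 8.** For every budget machine whose only input is $n$, there is a strongly connected VASS with $L\approx\max_e\mathrm{val}_e$. It is computable in polynomial time if the expressions are given as maxima of minima.

*Proof.* Write each expression as the maximum of $n$ and of *terms*, each a minimum of registers. Use a hub state and one state $p_e$ per register. The counters are $A_e,A'_e,U_e$ for each $e$, and one *wire* for each occurrence of a register in a term. The transitions are as follows.

- Entering $p_e$ from the hub decrements $U_e$. Returning has no effect.
- A loop at $p_e$ moves one unit from $A_e$ to $A'_e$ and increments every wire of $e$.
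- A loop at the hub moves one unit from $A'_e$ to $A_e$.
- For each term of $\alpha_e$, a loop at the hub decrements the wires of that term and increments $A_e$. Terms of $\beta_e$ increment $U_e$ instead.

Start from $n\mathbf1$, and let $f_e$ count the uses of the loop at $p_e$. Then $A_e+A'_e\le c\alpha_e(f)$, and $p_e$ has been visited at most $c\beta_e(f)$ times. So the visits form a $c$-run, and the length of the VASS run is $O(n+\max_ef_e)$.

Conversely, the VASS can follow any run of the machine by exhausting the hub loops before each firing. ∎

**Proof of Theorem B and Corollary C.** Given an input or register of rate $g$, Proposition 4 evaluates the following gadgets.

| New registers | Value |
|---|---|
| $\alpha_e=n,\ \beta_e=g$ | $ng$ |
| $\alpha_e=e,\ \beta_e=g$ | $2^g$ |
| $\alpha_e=e',\ \beta_e=g,\ \alpha_{e'}=n,\ \beta_{e'}=e$ | $n^g$ |
| $e_1,\dots,e_r$ with $r\ge2$, all amounts $e_1$, and budgets $e_2,\dots,e_r,g$ respectively | $F_{r+1}\circ g$ |

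Composing them gives every rate, and Lemma 8 proves Theorem B.

For Corollary C, add a step counter and an initial loop that distributes the input to all the original counters. The converse is Theorem A(1). ∎

**Proof of Theorem D(2).** Take a parity game without dead ends, with priorities $1,\dots,2k-2$ and initial vertex $v_0$. Even wins a play if the largest priority seen infinitely often is even.

Subdivide every edge by an Even vertex of priority $0$. From these vertices, also allow Even to jump to $v_0$ through a new vertex of priority $2k-1$. If Even wins the old game from $v_0$, she wins the new game from every vertex by jumping once. Otherwise Odd wins from $v_0$ by restarting his strategy after each jump.

Create a register for every vertex. Let $\psi$ be the minimum of its successors at Even vertices, and their maximum at Odd vertices.

- At priority $2j$, put $\alpha=\psi$ and $\beta=n^{k+1-j}$.
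- At priority $2l-1$, put $\alpha=2^{n^l}$ and $\beta=\psi$.

The auxiliary rates are built by the gadgets above. Selections with minimal covers correspond to positional strategies of Even.

Under such a selection, every component containing a cycle is in Case 1. Its terms $B(u_e,b_e)$ are $\preceq2^{n^{k+1}}$. A vertex of priority $2l-1$, on a simple cycle whose largest even priority is $2j$, contributes

$$2^{n^{k+1-j+l}}.$$

This is $\preceq2^{n^{k+1}}$ exactly when $2l-1<2j$. Products in acyclic components preserve that bound.

So a vertex has value $\preceq2^{n^{k+1}}$ under a selection exactly when that strategy wins from it. By Lemmas 3 and 8 and positional determinacy, $L=2^{O(n^{k+1})}$ if and only if Even wins the old game from $v_0$. In all cases $L=2^{O(n^{2k+1})}$. ∎

## 8. Algorithms

Termination can be tested first [8]. In a terminating VASS no $\Lambda_r$ is an empty minimum, because a generator with $s=w=0$ would yield a cycle with nonnegative update.

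The set $R$ need not be computed. A set $Y\ni n$ covers $\varphi_t$ exactly when $\mathcal K$ has no vector with $\mu_t>0$ that vanishes at $w_e$ for all $e\in Y$ and at $s_{i,q}$ for all $z_i\in Y$. This is a linear program. The same test works for $\varphi_{i,q}$, with $y_{i,q}$ in place of $\mu_t$.

**Proof of Theorem D(3).** Selections can be enumerated in polynomial space. The recursion for games in Section 6 has polynomial depth. Each use of Proposition 4 at most doubles the largest exponent $k$ and adds at most two functions $F_a$, of polynomially bounded index. So all rates along a branch have polynomial size, with $k$ in binary. ∎

**Proof of Theorem D(1).** Set all $z_i=n$. We find the rates of the registers in increasing order. The cover test then gives the rate of each $\varphi_t$, and hence of $L$.

Let $K$ consist of the inputs and the registers already treated. Let $K_g$ consist of those of rate $\preceq g$. A *block* is a nonempty set $C$ of other registers, with covers in $C\cup K$ that make $C$ a single component. Its *price* is the value in Proposition 4, taking the members of $K$ as inputs.

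The price bounds the true rate of every member from above. Conversely, take an untreated register of least rate and an optimal selection for it (Lemma 3). In the graph of untreated registers, take a bottom component reachable from it. This is a block whose price is at most that least rate. So it suffices to find a block of least price and add it to $K$.

The price is equivalent to one of polynomially many candidates:

$$g,\quad gh,\quad h^g,\quad B(g,h),\quad2^{B(g,h)},\quad F_a\circ g\quad(2\le a\le|E|+1),$$

where $g,h$ are known rates. Fix a candidate $\lambda$. Acyclic blocks of price $\preceq\lambda$ are found by testing whether $K_g$ covers $\alpha_e$ and $K_h$ covers $\beta_e$, for $gh\preceq\lambda$.

For other blocks we use parity games on the untreated registers. At $e$, Even chooses a *rule* and covers of $\alpha_e$ and $\beta_e$ whose known members lie in $K_\lambda$. Odd then follows an edge to an untreated register, with the priority given by the rule. A player who cannot move loses. Here Even wins an infinite play if the *least* recurring priority is even.

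List the known rates as $g_1\prec g_2\prec\cdots$ and put $g_0=1$. An edge *offers* $g_j$ if its priority is $2j$, and *requests* $g_j$ if its priority is $2j+1$. The parameters $g,h,u,v$ below range over the known rates.

*Game 1* has these rules:

- For $u\preceq h$ with $B(u,h)\preceq\lambda$: cover $\beta_e$ within $K_h$. The $\alpha$-edges offer $u$ if $u=h$ and request $u$ otherwise.
- For $g^v\preceq\lambda$: cover $\alpha_e$ within $K_g$. The $\beta$-edges request $v$.

*Game 2* is used when $\lambda\succeq2^{2^n}$:

- For $2^h\preceq\lambda$: cover $\beta_e$ within $K_h$. The $\alpha$-edges offer $h$.
- For $2^{B(u,v)}\preceq\lambda$, where $u$ and $v$ may also be $1$: the $\alpha$-edges request $u$ and the $\beta$-edges request $v$.

*Game 3* is played separately for each $2\le r\le|E|$ and $h$ with $F_{r+1}\circ h\preceq\lambda$:

- Cover $\beta_e$ within $K_h$. The $\alpha$-edges have priority $0$.
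- Choose a level $1\le j\le r$. The $\beta$-edges have priority $2j-1$ and the $\alpha$-edges have priority $\min(2j,2r-1)$.

For Game 3 we need one observation. A set has no cycle of $\beta$-edges and has rank at most $r-1$ exactly when it can be given levels $1,\dots,r$ that make all cycles even.

For $r=1$, both conditions say that the set is acyclic. For $r>1$, treat each cyclic component $D$ separately. In one direction, give $D\setminus D^-$ level $1$ and use induction on $D^-$ with levels $2,\dots,r$. In the other, no register of $D^-$ has level $1$, since that would create a cycle of least priority $1$, so induction applies to $D^-$.

**A cyclic block of price $\preceq\lambda$ gives Even a win.** In Case 1, use Game 1 with parameters $(u_e,b_e)$ or $(a_e,v_e)$. In Case 2, use Game 2, taking the first rule with $h=b_e$ at clocked registers with $u_e=b_e$, and the second with $(u_e,v_e)$ elsewhere. In both cases, the bottleneck of every simple cycle is offered on it, and nothing smaller is requested. In Case 3, use Game 3 with $h=\theta^*$, taking the first rule where $\theta_e\preceq\theta^*$.

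**A win for Even gives a block of price $\preceq\lambda$.** Take a bottom component reachable under a positional winning strategy. It is a block with $Z\preceq\lambda$ in which all cycles are even. If it is acyclic, its price is $\preceq\lambda^2\approx\lambda$, since rules exist only for non-polynomial $\lambda$.

Otherwise, in Games 1 and 2 every cycle contains an offer, hence a clocked register, so the rank is $1$. Every offer or request on a cycle bounds its bottleneck from above. The price is then $\preceq\lambda$, by Case 1 for Game 1 and by (4) and Lemma 1(e) for Game 2. For Game 3, use the observation and (5).

**Solving the games.** Even's winning region is the standard nested fixpoint $\nu Y_0\,\mu Y_1\cdots\Psi(Y_0,Y_1,\dots)$ over subsets of $E$. Here $\Psi$ gives the registers at which some rule admits covers whose edges of priority $j$ lead into $Y_j$. This monotone map is evaluated with polynomially many cover tests.

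A nested fixpoint of polynomial depth of a polynomial-time monotone map on subsets of a polynomial-size set can be computed in quasi-polynomial time [6, 3].

Finally, delete untreated registers from the game one at a time, as long as Even still wins somewhere. A minimal remaining set is a bottom component of a winning strategy, hence the register set of the required block. The whole algorithm solves polynomially many games. ∎
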